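\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\newcommand{\q}{{\mathfrak q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\sT}{{\mathsf T}}
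\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Near-derivations and sums of two nilpotent Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1963, O.H.\,Kegel asked whether a Lie ring that is a sum of two nilpotent subrings must be solvable. We
use recurrences with operator coefficients, resembling those of the {\it near-derivations\/} of Panyushev and
Yakimova, to settle this question in characteristic zero, with no restriction on the dimension. We prove that
{\bf (1)} a sum of two subalgebras of nilpotency class at most $c$ is solvable, and {\bf (2)} its derived
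length is bounded in terms of $c$ alone. Both assertions persist if the characteristic is large with
respect to $c$, and they yield bounds for some products of two nilpotent groups. The prime $2$ is a genuine
exception for groups, too: we exhibit a non-solvable $2$-group that is the product of an abelian subgroup
and a subgroup of class $2$.
\end{abstract}
\maketitle

\section{Introduction}
In this article, we study an old
problem on factorised Lie algebras. The Lie algebras in question are arbitrary. They need not be
finite-dimensional or finitely generated.

Let us say that a Lie algebra (or a Lie ring) $\q=\fa+\fb$ is a {\it $c$-sum}, if $\fa$ and $\fb$ are
nilpotent subalgebras of class at most $c$. The sum need not be direct. By It\^o's argument~\cite{It}, a
$1$-sum is metabelian. Kegel proved that an associative ring that is a sum of two nilpotent subrings is
nilpotent, and asked whether a Lie ring with this property is solvable~\cite{K63}. For finite-dimensional
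Lie algebras, the answer is known. It is affirmative in characteristic zero (Goto~\cite{Go}) and in odd
characteristic (Panyukov~\cite{Pa}, see also Zusmanovich~\cite{Zu}), and negative in characteristic~$2$
(Petravchuk~\cite{Pe}). The affirmative results rest on finite-dimensional structure theory and do not
bound the derived length in terms of $c$. To the best of our knowledge, the infinite-dimensional problem
has remained open in characteristic zero, and so has the existence of such a bound in finite dimension.

There are parallel questions for a group $G=AB$ with nilpotent subgroups $A$ and $B$. If $G$ is finite,
then it is solvable by the Kegel--Wielandt theorem~\cite{K61,Wi}. Whether its derived length is bounded in
terms of the classes of $A$ and $B$, and whether an infinite $G$ is solvable, are classical problems,
see~\cite{AFG}. Cossey and Stonehewer~\cite{CS} showed that the sum of the two classes is not a bound.

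Our results are the following.

\textbullet\ \ There is a number $\ell(c)$ such that every $c$-sum over a field of characteristic zero is
solvable of derived length at most $\ell(c)$ (Theorem~\ref{thm:main}).

\textbullet\ \ There is an integer $\nu(c)\ge 1$ such that $\nu(c){\cdot}\q^{(\ell(c))}=0$ for every Lie
{\bf ring} $\q$ that is a $c$-sum (Corollary~\ref{cor:rings}). Thus, Kegel's question has an affirmative
answer up to bounded torsion.

\textbullet\ \ The derived length of $G=AB$ is bounded in terms of the classes of $A$ and $B$, if $G$ is a
finite $p$-group of class less than $p$ or a finitely generated torsion-free nilpotent group
(Corollary~\ref{cor:groups}). For arbitrary groups, both problems above have a negative answer, even if
$A$ is of class $2$ and $B$ is abelian (Theorem~\ref{thm:two}).

Following Panyushev and Yakimova~\cite{PY}, we encode a sum of two subalgebras by a
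projection $D$. We take
tensors built from $D$ and the bracket, and derive them with respect to $\ad x$, where $x$ lies in $\fa$ or
$\fb$. For a $c$-sum, a linear recurrence holds, as for the near-derivations of~\cite{PY}, but its coefficients are operators rather than scalars.
This finiteness property has two consequences. First, certain ideals of $\q$ are generated in a bounded
number of steps. Second, in order to verify an identity, one may assume that $\ad x$ is locally finite.
Then $\q$ is graded by the eigenvalues of $\ad x$, and in characteristic zero these can be ordered.

Section~\ref{sect:PY} reviews some notions from~\cite{PY}, and the operator version of near-derivations is
developed in Section~\ref{sect:higher}. We then treat two special classes of $c$-sums: those in which one
summand acts nilpotently (Section~\ref{sect:nil}) and the graded ones (Section~\ref{sect:graded}). The
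general case is reduced to these in Section~\ref{sect:main}. Groups are considered in
Section~\ref{sect:groups}.

{\it\bfseries Notation.} Unless otherwise stated, the ground field is $\BC$. Write $\q^{(k)}$ for the terms
of the derived series ($\q^{(0)}=\q$) and $\dl\q$ for the derived length. The ideal $\q^{(k)}$ is spanned by
the values of the multilinear Lie monomial $\delta_k$ in $2^k$ variables, where $\delta_0(z)=z$ and
$\delta_{k+1}$ is the bracket of two copies of $\delta_k$ in disjoint variables. The PBW filtration of the
enveloping algebra $\cU(\q)$ is denoted by $\cU_s(\q)$, and $\cU(\q)$ acts on $\q$ via the adjoint
representation. If $X$ is a subspace of an $\fh$-module, then $\fh^n{\cdot}X$ is the span of all
$x_1\cdots x_nv$ with $x_i\in\fh$ and $v\in X$. Finally, $\Lie(\dots)$ is the subalgebra generated by the
listed subspaces.

\section{Near-derivations and projections}  \label{sect:PY}
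\noindent
We begin with the relevant constructions of Panyushev and Yakimova.

Let $\sT:\q^{\otimes m}\to\q$ be a multilinear operation and $d\in\gl(\q)$. Define pairwise commuting
operators $\mu,\lambda_1,\dots,\lambda_m$ on the space of such operations by
\[
  \mu\sT=d\circ\sT, \qquad (\lambda_i\sT)(z_1,\dots,z_m)=\sT(z_1,\dots,dz_i,\dots,z_m).
\]
The {\it derived operation\/} of $\sT$ is $\rho(d)\sT$, where $\rho(d)=\mu-\lambda_1-\ldots-\lambda_m$. For
$m=2$, the operator $d$ is called in~\cite{PY} a {\it near-derivation\/} of $\sT$, if $\rho(d)^2\sT$ is a
linear combination of $\sT$ and $\rho(d)\sT$. This extends Vinberg's quasi-derivations, for which
$\rho(d)^2\sT=0$. The benefit of this condition is that all derived operations lie in a plane, where one can
pass to the eigenvectors of $\rho(d)$. Two observations of~\cite{PY} are related to our setting.

\textbullet\ \ If $\q=\fa\oplus\fb$ is a direct sum of subalgebras (as a vector space), then the projection
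$D$ onto $\fa$ is a near-derivation of the Lie bracket $\sT$. Namely, $\rho(D)^2\sT=-\rho(D)\sT$,
see~\cite[Sect.\,5.3]{PY}.

\textbullet\ \ If $d$ is a derivation of $\q$, then deriving $\rho(D)\sT$ with respect to $d$ amounts to
replacing $D$ with $[d,D]$, see~\cite[Prop.\,3.3]{PY}.

{\it\bfseries Conventions.} {\sf (i)} For a $c$-sum $\q=\fa+\fb$, we fix a projection $D$ onto $\fa$ whose
kernel lies in $\fb$, and set $D'=I-D$. Then
\begin{equation}  \label{eq:kill}
   (\ad x)^c D=0 \quad (x\in\fa), \qquad (\ad y)^c D'=0\quad (y\in\fb).
\end{equation}
{\sf (ii)} The following facts are used without comment. A quotient of a $c$-sum is a $c$-sum. One has
$\cU(\q)=\cU(\fb)\,\cU(\fa)$. Any subspace $\fp\supset\fa$ equals $\fa+(\fp\cap\fb)$. A nilpotent Lie algebra
of class at most $c$ has derived length at most $c$.

\begin{ex}  \label{ex:abelian}
Suppose that $\fb$ is abelian and $d=\ad y$ with $y\in\fb$. Regard $D$ as a unary operation. Since $dD'=0$,
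we have $\rho(d)D=[d,D]=D'd$ and $\rho(d)^2D=-D'd^2$. Hence
\[
     \rho(d)^2D=-\lambda_1\,\rho(d)D .
\]
This is the relation of a near-derivation, except that the coefficient is an operator.
\end{ex}

\section{Near-derivations with operator coefficients}  \label{sect:higher}
\noindent
Example~\ref{ex:abelian} suggests the following notion.

\begin{df}
Let $\Lambda$ be a subalgebra of $\BC[\lambda_1,\dots,\lambda_m]$. We say that $d$ is a {\it near-derivation
of\/ $\sT$ of order $k$ over $\Lambda$}, if $\rho(d)^k\sT\in\sum_{j<k}\Lambda\,\rho(d)^j\sT$.
\end{df}

The near-derivations of~\cite{PY} correspond to $m=k=2$ and $\Lambda=\BC$. The role of the plane is now
played by a finitely generated $\Lambda$-module.

\subsection{Near-derivations and generation of ideals}
For a $c$-sum $\q=\fa+\fb$, consider the operation
\[
    \sT(z_1,\dots,z_c,v)=\ad(Dz_1)\cdots\ad(Dz_c)\,v .
\]
\begin{prop}  \label{prop:near}
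If $y\in\fb$, then $d=\ad y$ is a near-derivation of\/ $\sT$ of order $(c+1)^c$ over
$\Lambda=\BC[\lambda_1,\dots,\lambda_c]$.
\end{prop}
\begin{proof}
For $\theta=(\theta_1,\dots,\theta_c)$ with $\theta_i\in\{I,D',dD',\dots,d^{c-1}D'\}$, set
\[
   \sT_\theta(z_1,\dots,z_c,v)=\ad(\theta_1z_1)\cdots\ad(\theta_cz_c)\,v .
\]
Let $\mathbb U$ be the $\Lambda$-module generated by these $(c+1)^c$ operations. It contains $\sT$, because
$D=I-D'$. Since $d$ is a derivation, $\rho(d)\sT_\theta$ is the sum of the $c$ operations obtained by replacing
one $\theta_i$ with $[d,\theta_i]$. Here $[d,I]=0$ and $[d,d^jD']=d^{j+1}D'-(d^jD')d$. The last term
contributes $-\lambda_i\sT_\theta$, and $d^cD'=0$ by~\eqref{eq:kill}. Hence $\rho(d)$ is an endomorphism of the
$\Lambda$-module $\mathbb U$, and the Cayley--Hamilton theorem applies.
\end{proof}

\begin{thm}  \label{thm:ideal}
Set $K=c(c+1)^c$. If $X\subset\q$ is an $\fa$-submodule, then the ideal of $\q$ generated by $\fa^c{\cdot}X$ is
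contained in $\cU_K(\q){\cdot}X$.
\end{thm}
\begin{proof}
Take $y\in\fb$ and $d=\ad y$. By Proposition~\ref{prop:near}, there is a monic polynomial $g\in\Lambda[t]$ of
degree $(c+1)^c$ such that $g(\mu-\lambda_{c+1})\sT=0$. Write
$g(\mu)=g(\mu-\lambda_{c+1})+\lambda_{c+1}h$ with $h\in\Lambda[\mu,\lambda_{c+1}]$. Then
\[
      g(\mu)^c\,\sT=\lambda_{c+1}^c\, h^c\,\sT .
\]
The right-hand side vanishes for $v\in\fb$, since $d^c\fb=0$. The left-hand side vanishes for $v\in\fa$, since
$\sT$ does and $g(\mu)$ does not affect the argument $v$. Therefore, $g(\mu)^c\sT=0$.

The polynomial $g^c$ is monic of degree $K$, and the values of $\sT$ with $v\in X$ span $Y:=\fa^c{\cdot}X$. Thus,
$y^KY\subset\cU_{K-1}(\fb)Y$ for all $y\in\fb$. The powers $y^K$ span $\cU_K(\fb)$ modulo $\cU_{K-1}(\fb)$, so
$\cU_{K-1}(\fb)Y$ is $\fb$-stable. As $Y$ is an $\fa$-submodule of $X$, we obtain
$\cU(\q)Y=\cU(\fb)Y=\cU_{K-1}(\fb)Y\subset\cU_K(\q)X$.
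\end{proof}

\subsection{Near-derivations and free algebras}  \label{subs:free}
Next, we deal with all operations at once. Let $\mathcal V_c$ be the variety of Lie algebras equipped with a
linear operator $D$ that satisfies the multilinear identities
\begin{gather*}
  D^2z=Dz, \qquad D[Dz_0,Dz_1]=[Dz_0,Dz_1], \\
  \ad(Dz_1)\cdots\ad(Dz_c)Dz_0=0,\qquad \ad(D'z_1)\cdots\ad(D'z_c)D'z_0=0 .
\end{gather*}
Every $c$-sum, with its projection $D$, belongs to $\mathcal V_c$. Conversely, every algebra in $\mathcal V_c$
is a $c$-sum, where $\fa$ is the image of $D$ and $\fb$ is generated by the image of $D'$.

Let $\ff$ be the algebra in $\mathcal V_c$ with generators $x,z_1,\dots,z_m$ and the single relation $Dx=x$. Set
$d=\ad x$. The algebra $\ff$ is graded by the degrees in $z_1,\dots,z_m$. For $S\subset\{1,\dots,m\}$, let
$\ff_S$ be the component of degree $1$ in the $z_i$ with $i\in S$ and of degree $0$ in the other $z_i$. In
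particular, $\ff_\varnothing=\BC x$. For $i\in S$, let $\lambda_i$ act on $\ff_S$ by the substitution
$z_i\mapsto dz_i$. This makes $\ff_S$ a module over $\Lambda_S=\BC[\lambda_i\mid i\in S]$, and the operators $d$
and $D$ are $\Lambda_S$-linear.

\begin{prop}  \label{prop:fg}
The $\Lambda_S$-module $\ff_S$ is finitely generated.
\end{prop}
\begin{proof}
Use induction on $\#S\ge1$. If $S=\{i\}$, then set $E=\Lambda_Sz_i$. Otherwise, set
$E=\sum[\ff_{S'},\ff_{S''}]$, the sum over the partitions of $S$ into two nonempty subsets. In both cases, $E$ is
a finitely generated $d$-stable submodule. Since $\ff_\varnothing=\BC x$, the space $\ff_S$ is obtained from $E$
by repeatedly applying $d$ and $D$. We have $d^cD=0$ and $Dd^jD=d^jD$. Hence
$\ff_S=E+\sum_{j<c}d^jD(E)$.
\end{proof}

Thus, $\ad x$ is a near-derivation, over $\BC[\lambda_1,\dots,\lambda_m]$, of every multilinear operation built
from $D$, $\ad x$, and the bracket. As in~\cite{PY}, finiteness allows us to pass to eigenvectors.

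\begin{thm}  \label{thm:eigen}
Let $S=\{1,\dots,m\}$, $\Phi\in\ff_S$, and $r\le m$. Suppose that $(\lambda_1\cdots\lambda_r)^N\Phi\ne0$ for all
$N$. Then $\ff$ has a quotient $\q\in\mathcal V_c$ with a Lie algebra grading
$\q=\bigoplus_{\alpha\in\BC}\q_\alpha$ such that
\begin{itemize}
\item[\sf (i)] $D\q\subset\q_0$;
\item[\sf (ii)] the images of $z_1,\dots,z_r$ are homogeneous of nonzero degrees;
\item[\sf (iii)] the image of\/ $\Phi$ is nonzero.
\end{itemize}
\end{thm}
\begin{proof}
By the Nullstellensatz, the annihilator of $\Phi$ in $\Lambda_S$ lies in the maximal ideal $\fm$ of a point
$(\alpha_1,\dots,\alpha_m)$ with $\alpha_1\cdots\alpha_r\ne0$. By Proposition~\ref{prop:fg} and Krull's
intersection theorem, every element of $\bigcap_n\fm^n\ff_S$ is annihilated by an element of $1+\fm$. Hence
$\Phi\notin\fm^n\ff_S$ for some $n$.

Let $\q$ be the quotient of $\ff$ by the $D$-stable ideal generated by all $(d-\alpha_i)^nz_i$. This ideal is
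graded by the degrees in the $z_i$, and its component in $\ff_S$ is
$\sum_i(\lambda_i-\alpha_i)^n\ff_S\subset\fm^n\ff_S$. This gives {\sf (iii)}.

The elements of $\q$ annihilated by a nonzero polynomial in $d$ form a subalgebra. It contains $D\q$
by~\eqref{eq:kill}, so it is $D$-stable. As it contains the generators, it equals $\q$. Consequently, the
generalised eigenspaces of the derivation $d$ form a grading of $\q$, which satisfies {\sf (i)} and {\sf (ii)}.
\end{proof}

\section{Nilpotent actions and subideals}  \label{sect:nil}
\noindent
The results of this section hold over any field.

\begin{lm}  \label{lm:module}
Let $\fh=\fh_1+\fh_2$ be a sum of two subalgebras and $M$ an $\fh$-module. If\/
$\fh_1^p{\cdot}M=\fh_2^q{\cdot}M=0$, then $\fh^n{\cdot}M=0$ for $n=\binom{p+q}{p}-1$.
\end{lm}
\begin{proof}
If $pq=0$, then $M=0$. Otherwise, we use induction on $p+q$. Let $M_0$ be the space of vectors annihilated by
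$\fh_1$. Consider the submodules $M_1=\cU(\fh)M_0$ and $M_2=\fh{\cdot}M_1$. Since
$\fh\,\cU(\fh)=\fh_2\,\cU(\fh_2)+\cU(\fh)\fh_1$, we have $M_2\subset\fh_2{\cdot}M$. Hence $\fh_2^{q-1}$
annihilates $M_2$. Next, $\fh$ annihilates $M_1/M_2$, and $\fh_1^{p-1}$ annihilates $M/M_1$. It remains to add
the bounds for these three modules.
\end{proof}

The proof of the next result adapts Lazard's elimination process (see~\cite{Re}) to the presence of a second
subalgebra.

\begin{thm}  \label{thm:nil}
Let $\q=\fa+\fb$ be a $c$-sum such that $\fa^p{\cdot}\q\subset\fa$. Then $\dl\q\le c(p+1)^c$.
\end{thm}
\begin{proof}
1$^o$. Let us call a {\it system\/} a finite sequence $\mathcal T=(T_1,\dots,T_m)$ of subspaces of $\fb$, with
assigned degrees $e_i\in\{1,\dots,c\}$, such that $T_i\subset\fb^{e_i-1}{\cdot}\fb$ and
\begin{equation}  \label{eq:system}
     [\fa,T_i]\subset\fa+\Lie(T_{i+1},\dots,T_m) \quad\text{for all } i.
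\end{equation}
The space $\fp(\mathcal T)=\fa+\Lie(T_1,\dots,T_m)$ is stable under all $\ad T_i$, hence under
$\Lie(T_1,\dots,T_m)$. Therefore, it is a subalgebra. The {\it size\/} of $\mathcal T$ is the number of nonempty
words $i_1\dots i_s$ in the letters $1,\dots,m$ with $e_{i_1}+\ldots+e_{i_s}\le c$.

The spaces $T_i=\fb\cap(\fa+\fa^{i-1}{\cdot}\q)$, $i=1,\dots,p$, with all $e_i=1$, form a system, because
$\fa+T_i=\fa+\fa^{i-1}{\cdot}\q$. For this system, $\fp(\mathcal T)=\q$ and the size is $p+p^2+\ldots+p^c$.

2$^o$. Let $\mathcal T$ be any nonempty system. For $k\ge0$ and $2\le j\le m$, define $T_{0,j}=T_j$ and
$T_{k+1,j}=[T_1,T_{k,j}]$. Set $\fc_{-1}=0$ and
\[
   \fc_k=\Lie(T_{k',j}\mid k'\le k,\ j\ge2),\qquad \fc_{k,j}=\Lie(\fc_{k-1},T_{k,j+1},\dots,T_{k,m}).
\]
Then $\fc_{k,j}\subset\fc_k\subset\fc_{k+1,j}$. Looking at the generators, we also see that
$[T_1,\fc_{k,j}]\subset\fc_{k+1,j}$. We claim that
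\begin{equation}  \label{eq:elim}
     [\fa,T_{k,j}]\subset\fa+\fc_{k,j}.
\end{equation}
For $k=0$, this is~\eqref{eq:system}, which also gives $[\fa,T_1]\subset\fa+\fc_0$. If~\eqref{eq:elim} holds for
$k$, then
\begin{align*}
  [\fa,T_{k+1,j}]&\subset[[\fa,T_1],T_{k,j}]+[T_1,[\fa,T_{k,j}]] \\
   &\subset[\fa+\fc_0,T_{k,j}]+[T_1,\fa+\fc_{k,j}]\subset\fa+\fc_{k+1,j},
\end{align*}
and the claim follows.

3$^o$. Assign the degree $ke_1+e_j$ to $T_{k,j}$ and discard the spaces of degree greater than $c$, which are
zero. List the others by decreasing $k$ and, for equal $k$, by increasing $j$. By~\eqref{eq:elim}, this is a
system $\mathcal T'$. Replacing each letter $(k,j)$ with the word $1\dots1j$, where $1$ is repeated $k$ times,
gives a degree-preserving injection of the words for $\mathcal T'$ into the words for $\mathcal T$. The word $1$
is not in the image. Hence $\mathcal T'$ has smaller size than $\mathcal T$.

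The subalgebra $\fp(\mathcal T')$ is normalised by $T_1$, and together they generate $\fp(\mathcal T)$. Thus,
$\fp(\mathcal T')$ is an ideal of $\fp(\mathcal T)$. The quotient is a homomorphic image of a subalgebra of
$\fb$.

Starting with the system of 1$^o$, we reach the empty system, and thereby the subalgebra $\fa$, in at most
$p+\ldots+p^c$ steps. Therefore, $\dl\q\le c(1+p+\ldots+p^c)\le c(p+1)^c$.
\end{proof}

\section{Gradings and solvable ideals}  \label{sect:graded}
\noindent
Fix a total order on the additive group of $\BC$, for instance, the lexicographic one. In this section,
``bounded'' means bounded by a function of $c$.

\begin{thm}  \label{thm:graded}
There is a number $w=w(c)$ with the following property. Let $\q=\fa+\fb$ be a $c$-sum with a grading
$\q=\bigoplus_{\alpha\in\BC}\q_\alpha$ such that $\fa\subset\q_0$. Then the ideal $\fk$ generated by all
$\q_\alpha$ with $\alpha\ne0$ satisfies $\dl\fk\le w$.
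\end{thm}
Note that $\fb$ is {\bf not} assumed to be graded.
\begin{proof}
Set $\fn_+=\bigoplus_{\alpha>0}\q_\alpha$, $\fn_-=\bigoplus_{\alpha<0}\q_\alpha$, and
\[
   \fp_\pm=\q_0\oplus\fn_\pm,\qquad \fb_\pm=\fb\cap\fp_\pm,\qquad \fb_0=\fb\cap\q_0 .
\]
Then $\q_0=\fa+\fb_0$ and $\fp_\pm=\fa+\fb_\pm$. Hence $\q=\fb_++\fp_-$, and therefore
\begin{equation}  \label{eq:b-sum}
    \fb=\fb_++\fb_- .
\end{equation}
Since $\q=\fp_\pm+\fb$ and $\fb^c{\cdot}\fb=0$, we also have
\begin{equation}  \label{eq:b-nil}
    \fb_\pm^c{\cdot}\q\subset\fp_\pm .
\end{equation}

1$^o$. {\it Leading terms.} A nonzero homogeneous element $e\in\fn_+$ is the highest component of an element of
$\fb_+$, namely of $e-a$ for a suitable $a\in\fa$. An element of $\fb_0$ is its own highest component. Taking
highest components in the identity $\fb_+^c{\cdot}\fb_+=0$, we see that the subalgebra $\fb_0\oplus\fn_+$ is
nilpotent of class at most $c$. As $\fp_+$ is graded, \eqref{eq:b-nil} implies in the same way that
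$\fn_+^c{\cdot}\q\subset\fp_+$. Then $\fn_+^{c+1}{\cdot}\q\subset\fn_+$. The same arguments apply to $\fn_-$.
Thus,
\begin{equation}  \label{eq:leading}
    \fb_0^c{\cdot}\fn_\pm=0,\qquad \fn_\pm^c{\cdot}\fn_\pm=0, \qquad \fn_\pm^{2c+1}{\cdot}\q=0 .
\end{equation}

2$^o$. {\it The subalgebras $\fp_\pm$.} Let $\fz$ be the kernel of the representation of $\q_0$ in
$M=\fn_+\oplus\fn_-$. It is an ideal of $\q$. Its centraliser is an ideal containing $M$, whence $[\fz,\fk]=0$.
The $c$-sum $\q_0/\fz$ embeds in $\End M$, and $\fb_0^{2c}{\cdot}\End M=0$ by~\eqref{eq:leading}. By
Theorem~\ref{thm:nil}, with the summands interchanged, $\dl(\q_0/\fz)$ is bounded. As $\fn_\pm$ is an ideal of
$\fp_\pm$ of class at most $c$, there is a bounded $k$ such that $\fp_\pm^{(k)}\subset\fz$.

3$^o$. {\it Ideals inside $\fp_\pm$.} Consider the standard filtration attached to a subalgebra
(cf.~\cite{We}):
\[
    F_{-1}=\q,\qquad F_i=\{v\in\q\mid\cU_i(\q)v\subset\fp_+\}\quad (i\ge0).
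\]
Here $F_0=\fp_+$ and $F_{i+1}=\{v\in F_i\mid[\q,v]\subset F_i\}$ for $i\ge0$. Each $F_i$ is a
$\fp_+$-submodule, because $\cU_i(\q)$ is $\ad\q$-stable. For $i\ge 0$, the bracket induces an embedding of
$\fp_+$-modules
\[
     F_i/F_{i+1}\hookrightarrow\Hom(\q/\fp_+,\,F_{i-1}/F_i).
\]
By~\eqref{eq:b-nil} and induction on $i$, the module $F_{i-1}/F_i$ is annihilated by $\fb_+^{(i+1)c}$.

Since $\cU_i(\q)\subset\cU(\fp_+)\,\cU_i(\fn_-)$, one may replace $\cU_i(\q)$ with $\cU_i(\fn_-)$ in the
definition of $F_i$. Now \eqref{eq:leading} shows that $F_{2c}=F_{2c+1}$. Hence $\fj_+:=F_{2c}$ is an ideal of
$\q$. It lies in $\fp_+$, and $\fb_+^n{\cdot}\q\subset\fj_+$ for $n=c(2c+1)^2$. Likewise, there is an ideal
$\fj_-$ of $\q$ such that $\fb_-^n{\cdot}\q\subset\fj_-\subset\fp_-$.

4$^o$. {\it Conclusion.} Set $\fj=\fj_++\fj_-$. By~\eqref{eq:b-sum} and Lemma~\ref{lm:module}, a bounded power
of $\fb$ annihilates $\q/\fj$. By Theorem~\ref{thm:nil}, $\q^{(l)}\subset\fj$ for a bounded $l$. It follows from
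2$^o$ that $\fj^{(2k)}\subset\fz$. Therefore, $\fk^{(l+2k)}\subset\fk\cap\fz$, and the last ideal is abelian.
\end{proof}

\section{Solvability of sums of nilpotent subalgebras}  \label{sect:main}
\noindent
From now on, $K$ is the constant of Theorem~\ref{thm:ideal}, $w$ is that of Theorem~\ref{thm:graded}, and
$r=2^w$. First, we turn Theorem~\ref{thm:graded} into an identity that holds in all $c$-sums.

\begin{prop}  \label{prop:identity}
There is $N=N(c)$ such that, in every $c$-sum $\q=\fa+\fb$,
\[
     \delta_w(u_1x^Nv_1,\dots,u_rx^Nv_r)=0
\]
for all $x\in\fa$, $u_i\in\cU_K(\q)$, and $v_i\in\q$.
\end{prop}
\begin{proof}
It suffices to treat the case in which $u_i$ is a product of $s_i\le K$ elements of $\q$. There are finitely
many tuples $(s_1,\dots,s_r)$, so we fix one. In the algebra $\ff$ of Section~\ref{subs:free} with
$m=r+\sum s_i$, consider
\[
    \Phi=\delta_w(u_1z_1,\dots,u_rz_r),
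\]
where now $u_i$ is a product of $s_i$ of the generators $z_{r+1},\dots,z_m$, each generator being used once.
We have to show that $(\lambda_1\cdots\lambda_r)^N\Phi=0$ for some $N$.

If this is not so, then take the graded quotient provided by Theorem~\ref{thm:eigen}. There, all $u_iz_i$ lie in
the ideal $\fk$ of Theorem~\ref{thm:graded}. Hence the image of $\Phi$ lies in $\fk^{(w)}=0$, a contradiction.
\end{proof}

The same element $x$ occurs here in all $r$ arguments. The next lemma removes this restriction.

\begin{lm}  \label{lm:polar}
For any positive $r,N,c,n$, there is $N'$ with the following property. If\/ $\fh$ is a nilpotent Lie algebra of
class at most $c$ and $M$ is an $\fh$-module with $[\fh,\fh]^n{\cdot}M=0$, then
\[
     (\fh^{N'}{\cdot}M)^{\otimes r}\subset\sum_{x\in\fh}(x^NM)^{\otimes r}.
\]
\end{lm}
\begin{proof}
Let $H$ be the image of $\cU(\fh)$ in $\End M$. Consider its two-sided ideals $P=\fh H$ and $J=[\fh,\fh]H$. In
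$H^{\otimes r}$, let $\cR$ be the {\bf right} ideal generated by all $(x^N)^{\otimes r}$ with $x\in\fh$. Set
\[
   W_s=(P^s)^{\otimes r},\qquad \cN=\sum_{i=1}^r H^{\otimes(i-1)}\otimes J\otimes H^{\otimes(r-i)}.
\]
Since $J^n=0$, we have $\cN^{rn}=0$. It is enough to prove that $W_{N'}\subset\cR$.

(a) Let $V$ be a vector space with basis $e_1,\dots,e_r$. Regard the $r$-th tensor power of its symmetric
algebra as the algebra of polynomial functions on $(V^*)^r$. If $(\xi_1,\dots,\xi_r)$ is a common zero of all
$(x^N)^{\otimes r}$ with $x\in V$, then $\xi_1(x)\cdots\xi_r(x)\equiv0$, and so some $\xi_i$ is zero. By the
Nullstellensatz, the ideal generated by these functions contains $e_1^{N_0}\otimes\dots\otimes e_r^{N_0}$ for
some $N_0=N_0(r,N)$.

The algebra $H/J$ is commutative. Specialising the $e_i$, we see that
$x_1^{N_0}\otimes\dots\otimes x_r^{N_0}\in\cR+\cN$ for all $x_i\in\fh$. As the $N_0$-th powers span the
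$N_0$-th symmetric power of $\fh$, this means that $W_{N_0}\subset\cR+\cN$.

(b) Move an element of $[\fh,\fh]$ to the right across a product of $s+c$ elements of $\fh$. In each nonzero
term of the result, fewer than $c$ of these elements are absorbed in the commutator. Hence
$JP^{s+c}\subset P^sJ$ and $\cN W_{s+c}\subset W_s\cN$. Together with (a), this yields
\[
    W_{s+N_0+c}=W_{N_0}W_{s+c}\subset\cR+W_s\cN \qquad (s\ge0).
\]
Applying this inclusion $rn$ times, we get $W_{N'}\subset\cR$ for $N'=rn(N_0+c)$.
\end{proof}

\begin{thm}  \label{thm:main}
There is a number $\ell(c)$ such that $\dl\q\le\ell(c)$ for every $c$-sum $\q=\fa+\fb$ over a field of
characteristic zero.
\end{thm}
\begin{proof}
Replacing $\q$ with $\q\otimes_\BQ\BC$, we may assume that the ground field is $\BC$. Let us prove the following
statement by descending induction on $j=c,\dots,0$.
\begin{itemize}
\item[$(\ast_j)$] There is an ideal $\fj\subset\q$ such that $\dl\fj\le(c-j)w$ and
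$(\fa^{(j)})^{n_j}{\cdot}\q\subset\fj$, where $n_j$ depends only on $c$ and $j$.
\end{itemize}
For $j=c$, take $\fj=0$ and $n_c=1$. Suppose that $(\ast_{j+1})$ holds, and factor out the corresponding ideal.
Then $\fh:=\fa^{(j)}$ satisfies $[\fh,\fh]^{n_{j+1}}{\cdot}\q=0$. Apply Lemma~\ref{lm:polar} to $M=\q$, with $N$
as in Proposition~\ref{prop:identity}, and set $X=\fh^{N'}{\cdot}\q$.

For fixed $u_i\in\cU_K(\q)$, the linear map
\[
    v_1\otimes\dots\otimes v_r\mapsto\delta_w(u_1v_1,\dots,u_rv_r)
\]
vanishes on $(x^N\q)^{\otimes r}$ for each $x\in\fh$. Hence it vanishes on $X^{\otimes r}$. In other words,
$\delta_w$ is identically zero on the space $\cU_K(\q){\cdot}X$.

Since $\fh$ is an ideal of $\fa$, the space $X$ is an $\fa$-submodule. By Theorem~\ref{thm:ideal}, the ideal
generated by $\fa^c{\cdot}X$ lies in $\cU_K(\q){\cdot}X$. Thus, its derived length is at most $w$. As it contains
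$\fh^{N'+c}{\cdot}\q$, its preimage in the initial algebra satisfies $(\ast_j)$ with $n_j=N'+c$.

Finally, $(\ast_0)$ and Theorem~\ref{thm:nil}, applied to $\q/\fj$, give $\dl\q\le cw+c(n_0+1)^c$.
\end{proof}

\begin{cl}  \label{cor:rings}
There is an integer $\nu(c)\ge1$ such that $\nu(c){\cdot}\q^{(\ell(c))}=0$ for every Lie ring $\q$ that is a
$c$-sum. In particular, Theorem~\ref{thm:main} holds over every field whose characteristic does not divide
$\nu(c)$.
\end{cl}
\begin{proof}
Otherwise, for each $n$ there are a $c$-sum $\q[n]$ and a value $v_n\in\q[n]$ of $\delta_{\ell(c)}$ with
$n!\,v_n\ne0$. The Cartesian product $\q=\prod_n\q[n]$ is a $c$-sum, and $(v_n)$ is a value of
$\delta_{\ell(c)}$ of infinite additive order. Then $\q\otimes\BQ$ contradicts Theorem~\ref{thm:main}.
\end{proof}

\section{Sums of Lie algebras versus products of groups}  \label{sect:groups}
\noindent
We use below the Lazard and Mal'cev correspondences, see~\cite{Kh}. The former turns a finite $p$-group of class
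less than $p$ into a Lie ring on the same set. It takes subgroups to subrings and preserves the class and the
derived length. By the latter, a finitely generated torsion-free nilpotent group is a Zariski dense subgroup of
a complex unipotent group.

\begin{cl}  \label{cor:groups}
Let $G=AB$, where $A$ and $B$ are nilpotent subgroups of class at most $c$. The derived length of $G$ is bounded
by a function of $c$ in each of the following cases:
\begin{itemize}
\item[\sf (i)] $G$ is a finite $p$-group of class less than $p$;
\item[\sf (ii)] $G$ is finitely generated, torsion-free, and nilpotent.
\end{itemize}
\end{cl}
\begin{proof}
{\sf (i)} In the Lazard Lie ring, $|A+B|=|A|{\cdot}|B|/|A\cap B|=|G|$. Hence this ring is a $c$-sum. If $p$ does
not divide $\nu(c)$, then $\dl G\le\ell(c)$. Otherwise, the class of $G$ is less than $\nu(c)$.

{\sf (ii)} Let $\bar A$ and $\bar B$ be the closures of $A$ and $B$ in the unipotent group $\bar G$. They are of
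class at most $c$, and the $\bar A\times\bar B$-orbit $\bar A\bar B$ is dense in $\bar G$. Its tangent space at
the identity is the sum of the Lie algebras of $\bar A$ and $\bar B$. Thus, the Lie algebra of $\bar G$ is a
$c$-sum and $\dl G\le\ell(c)$.
\end{proof}

In characteristic $2$, Petravchuk~\cite{Pe} found a non-solvable Lie algebra that is a sum of an abelian and a
nilpotent subalgebra. This phenomenon can be transferred to groups by a standard device, namely, by taking the
points of an infinitesimal group scheme over a ring with many nilpotents. We know of no earlier record of this
consequence, so we give a direct construction.

For $1\le n\le\infty$, let $R$ be the commutative $\BF_2$-algebra with $n$ generators $t_i$ and relations
$t_i^2=0$. Let $\fm$ be its maximal ideal. Then $u^2=0$ for {\bf every} $u\in\fm$. Set
\[
    G_n=\{g\in GL_3(R)\mid g^{\sf t}g=I,\ \ g\equiv I \bmod\fm\}.
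\]
If $n<\infty$, then $G_n$ is a finite $2$-group, and $G_\infty$ is the union of these groups. Let
$A\subset G_n$ be the stabiliser of the column $\one=(1,1,1)^{\sf t}$, and let $B\subset G_n$ be the subgroup of
diagonal matrices.

\begin{thm}  \label{thm:two}
We have $G_n=AB$, where $A$ is nilpotent of class at most $2$ and $B$ is elementary abelian. If $n\ge2^k$, then
$\dl G_n>k$. In particular, $G_\infty$ is not solvable.
\end{thm}
\begin{proof}
1$^o$. Every element of $1+\fm$ has square $1$. Hence $B$ consists of all diagonal matrices with diagonal entries
in $1+\fm$, and it is elementary abelian. For any $g\in G_n$, there is therefore $b\in B$ with $g\one=b\one$.
Thus, $G_n=BA=AB$.

2$^o$. Since $\one^{\sf t}\one=1$, we have $R^3=R\one\oplus\one^\perp$, and $A$ acts faithfully on $\one^\perp$.
In the basis $(1,1,0)^{\sf t}$, $(0,1,1)^{\sf t}$ of $\one^\perp$, the standard bilinear form has the matrix
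$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. In characteristic $2$, a matrix preserving this form
has determinant $1$. Hence $A$ embeds in the group of all $h\in SL_2(R)$ with $h\equiv I\bmod\fm$.

Let $\alpha$ be the upper left entry of such an $h$. Then $\alpha^2=1$, so both the determinant and the upper
left entry of $\alpha h$ equal $1$. Consequently, $h=\alpha f(v)e(u)$ with $u,v\in\fm$, where
\[
   e(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad f(v)=\begin{pmatrix}1&0\\v&1\end{pmatrix}.
\]
As $u^2=v^2=0$, we have $e(u)f(v)=(1+uv)f(v)e(u)$. Thus, all commutators in this group are scalar matrices, and
$A$ is of class at most $2$.

3$^o$. In terms of matrix units, set $X_1=E_{23}+E_{32}$, $X_2=E_{13}+E_{31}$, and $X_3=E_{12}+E_{21}$. Then
$I+uX_i\in G_n$ for $u\in\fm$. If $\{i,j,l\}=\{1,2,3\}$, then the commutator of $I+uX_i$ and $I+vX_j$ equals
\[
    \bigl((I+uX_i)(I+vX_j)\bigr)^2=I+uv(X_iX_j+X_jX_i)=I+uvX_l .
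\]
By induction on $k$, the group $G_n^{(k)}$ contains $I+uX_i$ for each $i$ and each product $u$ of $2^k$ elements
of $\fm$. If $n\ge 2^k$, then the product $t_1\cdots t_{2^k}$ is nonzero.
\end{proof}

\begin{rmk}
Petravchuk's example shows that $\nu(c)$ cannot always be taken equal to $1$. We do not know whether it can be
taken to be a power of $2$. Thus, Kegel's question remains undecided for infinite-dimensional Lie algebras whose
characteristic is odd and small with respect to $c$. Our proof invokes the Nullstellensatz twice, and we have not
extracted numerical values of $\ell(c)$ and $\nu(c)$ from it.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AFG} B.~Amberg, S.~Franciosi, and F.~de Giovanni, {\it Products of groups}, Clarendon Press, Oxford,
1992.

\bibitem{CS} J.~Cossey and S.~Stonehewer, On the derived length of finite dinilpotent groups,
{\it Bull. London Math. Soc.} {\bf 30} (1998), 247--250.

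\bibitem{Go} M.~Goto, Note on a characterization of solvable Lie algebras,
{\it J. Sci. Hiroshima Univ. Ser. A-I} {\bf 26} (1962), 1--2.

\bibitem{It} N.~It\^o, \"Uber das Produkt von zwei abelschen Gruppen, {\it Math. Z.} {\bf 62} (1955), 400--401.

\bibitem{K61} O.H.~Kegel, Produkte nilpotenter Gruppen, {\it Arch. Math.} {\bf 12} (1961), 90--93.

\bibitem{K63} O.H.~Kegel, Zur Nilpotenz gewisser assoziativer Ringe, {\it Math. Ann.} {\bf 149} (1963),
258--260.

\bibitem{Kh} E.I.~Khukhro, {\it $p$-Automorphisms of finite $p$-groups}, Cambridge Univ. Press, 1998.

\bibitem{Pa} V.V.~Panyukov, On the solubility of Lie algebras of positive characteristic that are sums of two
nilpotent subalgebras, {\it Russian Math. Surveys} {\bf 45} (1990), no.~4.

\bibitem{PY} D.I.~Panyushev and O.S.~Yakimova, Near-derivations and their applications to Lie algebras,
arXiv:2603.29447.

\bibitem{Pe} A.P.~Petravchuk, Lie algebras decomposable into a sum of an abelian and a nilpotent subalgebra,
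{\it Ukrainian Math. J.} {\bf 40} (1988), no.~3.

\bibitem{Re} C.~Reutenauer, {\it Free Lie algebras}, Clarendon Press, Oxford, 1993.

\bibitem{We} B.Yu.~Weisfeiler, Infinite-dimensional filtered Lie algebras and their connection with graded Lie
algebras, {\it Funct. Anal. Appl.} {\bf 2} (1968), 88--89.

\bibitem{Wi} H.~Wielandt, \"Uber Produkte von nilpotenten Gruppen, {\it Illinois J. Math.} {\bf 2} (1958),
611--618.

\bibitem{Zu} P.~Zusmanovich, A Lie algebra that can be written as a sum of two nilpotent subalgebras is
solvable, {\it Math. Notes} {\bf 50} (1991), 909--912.

\end{thebibliography}
\end{document}
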